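# The length conjecture for two-bridge knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** The 3d quantum trace map was introduced in order to state the length conjecture, which predicts the asymptotic expansion of the Kashaev invariant of a hyperbolic knot in the presence of an auxiliary link. We prove this prediction to all orders, for every hyperbolic two-bridge knot and every link in its complement. The expansion is the perturbative state integral of the Sakuma–Weeks triangulation with the quantum trace of the link inserted. For arbitrary hyperbolic knots, we show that such a series is determined by the skein relations.

## 1. Introduction

Quantum trace maps translate between two quantizations of the $\mathrm{SL}_2$ character variety: the skein module, spanned by links, and the quantum tori attached to an ideal triangulation. For surfaces the map is due to Bonahon and Wong [BW]. For 3-manifolds it was constructed in [PP, GY], and Panitch and Park [PP2] recovered it from the quantum UV-IR map. The 3d map had been conjectured by Agarwal, Gang, Lee and Romo [AGLR] for a definite purpose. It inserts a link into a state integral, and their *length conjecture* says that the result governs colored Jones polynomials.

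Let $K\subset S^3$ be a hyperbolic knot with complement $Y$ and meridian $m$. Put
$$\hbar=2\pi i/N,\qquad A=-e^{\hbar/4}.$$
We use the following notation.

- For a framed link $L\subset Y$, $\langle K\cup L\rangle_N$ is the Kauffman bracket of $K\cup L$, with $K$ carrying the $N$-dimensional color, normalized by the $N$-colored unknot. For $L=\emptyset$ this is the Kashaev invariant, up to a phase [MM].
- $\rho$ is a discrete faithful representation of $\pi_1Y$ with $\operatorname{tr}\rho(m)=-2$. Of the two complex conjugate choices we take the one specified in Section 2.4, at which the state integral grows exponentially.
- $L(\rho)=\prod_i(-\operatorname{tr}\rho(L_i))$, a product over the components of $L$. Up to sign, its factors are $2\cosh(\ell_i/2)$, where $\ell_i$ is the complex length of $L_i$.

**Theorem A (Length conjecture for two-bridge knots).** *Let $K$ be a hyperbolic two-bridge knot. Then $\langle K\rangle_N\neq0$ for all large $N$, and for every framed link $L\subset Y$ there is an asymptotic expansion to all orders*
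$$\frac{\langle K\cup L\rangle_N}{\langle K\rangle_N}\sim\psi_K(L)=L(\rho)+\psi_1(L)\hbar+\psi_2(L)\hbar^2+\cdots .$$
*Here $\psi_K(L)$ is the normalized formal Gaussian expansion at $\rho$ of the state integral of the Sakuma–Weeks triangulation, with the quantum trace of $L$ inserted along the bridge sphere (Definition 4.3).*

The second theorem shows that this series is intrinsic. A *perturbative functional* (Definition 4.4) is a $\mathbb C[[\hbar]]$-valued solution of the skein relations that is concentrated at $\rho$.

**Theorem B.** *Every hyperbolic knot has at most one perturbative functional, and for two-bridge knots it is $\psi_K$.*

*Let $\mathcal T$ be an ideal triangulation on which the series of [AGLR] is defined at $\rho$. Suppose that the 3d quantum trace of [PP] satisfies the meridian formula on $\mathcal T$, which is part III of the conjecture in [AGLR]. Then the series of [AGLR] is a perturbative functional. In particular it does not depend on $\mathcal T$, and for two-bridge knots it satisfies the all-order length conjecture.*

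We do not prove the meridian formula here. Theorem A does not use it.

The conjecture was verified in [AGLR] for one curve and its double in the figure-eight complement, analytically to first order and numerically to second. Panitch and Romo [PR] proved it to first order for twist knots with at least six full twists, building on [CZ]. We know of no published all-order result. We do not assume any asymptotics of $\langle K\rangle_N$, such as those of [Oh, CZ, Mu]. The growth rate predicted by the volume conjecture comes out of the proof.

Our method is to compare $N$ with $N+2$. We construct a matrix of integrals $Z(b)$, holomorphic near $b=1$, whose values at $b^2=1\pm1/N$ give a linear recurrence in $N$ for the vector of all insertions. The eigenvalues of the limiting recurrence are read off from the volumes of the parabolic representations. The value at $b^2=1/N$ shows that the largest eigenvalue occurs.

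Several ideas are borrowed. That Kashaev invariants should be tied together by a holomorphic cocycle is due to Garoufalidis and Zagier [GZ]. State integrals were evaluated at rational $b^2$ in [GK], and Mordell-type kernels were used to reach the trivial connection in [GGMW, Wh]. Chain integrals for layered triangulations appear in [TY], and contours given by angle structures in [AK, BGP].

It would be interesting to treat bridge spheres with more punctures, where we do not know how to control solutions of the gluing equations at infinity.

### Organization of the paper

Section 2 reviews the quantum trace of the bridge sphere. Section 3 expresses the colored Jones polynomials through it. Section 4 constructs $\psi_K$ and proves Theorem B, given Theorem A. Section 5 constructs $Z(b)$, and Section 6 studies it at rational $b^2$, at $b=1$, and for small $b$. Theorem A is proved in Section 7, and Section 8 contains an example.

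## 2. Quantum trace of the bridge sphere

### 2.1. Slopes

A slope $r\in\mathbb Q\cup\{\infty\}$ determines a curve $\gamma_r$ and two ideal arcs on the four-punctured sphere. A positively ordered Farey triple $T=(r_1,r_2,r_3)$ determines a triangulation. Write $\gamma_i=\gamma_{r_i}$, and let $r_i'$ be the other slope adjacent to the remaining two. There are two moves,
$$\mathsf LT=(r_2,r_1',r_3),\qquad \mathsf RT=(r_3,r_2,r_1').$$
Slopes fall into three classes modulo 2. Every triple contains one slope of each class, and $r_1\equiv r_1'$.

The knot $K$ is a union of two trivial tangles, in whose exteriors $\gamma_{r_-}$ and $\gamma_{r_+}$ bound discs. The Farey triangles between these slopes give triples $T_j=\mathsf w_jT_{j-1}$ for $1\le j\le k$, with $\mathsf w_j\in\{\mathsf L,\mathsf R\}$. Here $r_-$ is the first member of $T_0$, and $r_+$ is $r_1'$ for $T_k$.

Since $K$ is a knot, $r_-\not\equiv r_+$ and $p=|\det(r_-,r_+)|$ is odd. Put $d=(p+1)/2$.

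### 2.2. The quantum trace

Let $VU=qUV$ and $t^2=q$. Give the two arcs of slope $r_i$ the shear coordinates $\nu_i^{\pm1}X_i$, where
$$X_1=-t\nu_1U,\qquad X_2=-t^{-1}\nu_2V^{-1},\qquad [X_1X_2X_3]=\mu\nu_1\nu_2\nu_3 .$$
Brackets denote Weyl ordering. The scalars $\mu$ and $s_i=\nu_i^2$ fix the peripheral loops, and $\nu_i$ depends only on the class of $r_i$. If all $s_i=1$, each peripheral loop has square $\mu+2+\mu^{-1}$. The quantum trace [BW] is
$$\gamma_1=[X_2X_3]+[X_2X_3]^{-1}+[X_2^{-1}X_3]+(\nu_2+\nu_2^{-1})X_3+(\nu_3+\nu_3^{-1})X_2^{-1},$$
and cyclically. Thus $\gamma_1=-t^{-1}\nu_3\nu_2^{-1}g_1$, $\gamma_2=-t\nu_1\nu_3\,g_2$ and $\gamma_3=-(t\nu_1\nu_2)^{-1}g_3$, where
$$\begin{aligned}
g_1&=\mu U^{-1}(1-V)(s_2-V)+q(1+s_3^{-1})V+q(\mu s_3)^{-1}U,\\
g_2&=\mu V+(1+s_3^{-1})U+(q\mu s_1s_3)^{-1}(1-U)(1-s_1U)V^{-1},\\
g_3&=U^{-1}\big(-V+1+s_2-s_2(1-U)(1-s_1U)V^{-1}\big).
\end{aligned}\tag{2.1}$$
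The skein relations of the four-punctured sphere [BP] read
$$\gamma_i\gamma_{i+1}=t^{-1}\gamma_{i+2}+t\gamma_{i+2}'+c_i,\qquad \gamma_{i+1}\gamma_i=t\gamma_{i+2}+t^{-1}\gamma_{i+2}'+c_i.\tag{2.2}$$
The $c_i$ are scalars, equal to $2(\mu+2+\mu^{-1})$ when all $s_i=1$. We orient triples so that $t=A^2$.

A move acts by the flip
$$\mathrm{Fl}:\ U\mapsto s_1^{-1}U,\qquad V\mapsto(1-qU)(1-qs_1^{-1}U)V,$$
followed by one of the substitutions
$$\mathsf L:(U,V)\mapsto(V,q^{-1}U^{-1}),\qquad \mathsf R:(U,V)\mapsto(W,V),\qquad W=-(q\mu)^{-1}UV^{-1}.\tag{2.3}$$
It carries $\gamma_r$, written in $T$, to $\gamma_r$ written in the new triple. This is the naturality of the quantum trace. It can also be checked on $\gamma_2$ and $\gamma_3$ from (2.1).

**Lemma 2.1.** *Write $\gamma_{r_-}$ in $T_j$, $j\geq1$. Its highest power of $V$ is positive, and equals $p$ if $j=k$. The lowest power of $V$ in $\mathrm{Fl}(\gamma_{r_-})$ is negative. Both extreme coefficients are signed monomials in $U$ and the parameters.*

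*Proof.* Suppose two adjacent slopes have monomial extreme coefficients and positive degrees, and one common neighbor has degree less than their sum. By (2.2), the other common neighbor has a monomial extreme coefficient and degree equal to the sum. This hypothesis propagates outward in the Farey tessellation.

For the highest power, start from $\gamma_1,\gamma_2,\gamma_3$, which have degrees $2,1,1$. We reach $r_-$ with degree $|\det(r_-,r_1')|$.

After the flip, $\gamma_1$ has no negative powers of $V$. Its constant term is $\theta+\theta^{-1}$, where $\theta=-tU/(\mu s_1\nu_2\nu_3)$. List the neighbors of $\gamma_1$ as $\delta_l$, $l\in\mathbb Z$, with $\delta_0=\gamma_2$ and $\delta_{-1}=\gamma_3$. By (2.2) they have degree at most one in $V^{-1}$, and their $V^{-1}$-coefficients satisfy
$$(\theta+\theta^{-1})d_l=t\,d_{l+1}+t^{-1}d_{l-1}.$$
By (2.1), $d_0=t^{-1}\theta d_{-1}$ is a monomial, so $d_l=(t^{-1}\theta)^ld_0$. Now proceed outward from the pairs $(\delta_l,\delta_{l+1})$. $\square$

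### 2.3. The classical limit

Set $t=\nu_i=\mu=1$. Attach numbers $\lambda_r$ to the slopes so that $\lambda_1\lambda_1'=\lambda_2^2+\lambda_3^2$ for every triple, and
$$U=-\frac{\lambda_2^2}{\lambda_3^2},\qquad V=-\frac{\lambda_1^2}{\lambda_3^2},\qquad 1-U=\frac{\lambda_1\lambda_1'}{\lambda_3^2}.\tag{2.4}$$
The quantity $\kappa=(\lambda_1^2+\lambda_2^2+\lambda_3^2)/\lambda_1\lambda_2\lambda_3$ does not depend on the triple. We have $\lambda_1'=\kappa\lambda_2\lambda_3-\lambda_1$ and $\gamma_r=(\kappa\lambda_r)^2-2$.

Let $P_j=\lambda_{r_-}/\lambda_c$, where $c$ is the member of $T_j$ in the class of $r_-$. The last recursion shows that $P_j$ is an integral Laurent polynomial in the coordinates $U,V$ of $T_j$. Put $\mathcal R(V)=P_k(1,V)=\sum_l\mathcal R_lV^l$. This is Riley's polynomial [Ri].

**Lemma 2.2.**
1. *For $l>0$, the coefficient of $V^{-l}$ in $P_k$ is divisible by $(1-U)^{2l}$.*
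2. *$\mathcal R$ has degree $d-1$ and simple roots, and $\mathcal R(0)=\pm1$.*
3. *Take $g_1-2$ and $g_2+g_3-4$ in $T_0$, rewrite them in $T_k$, and set $U=1$. Their greatest common divisor is $V\mathcal R(V)$.*

*Proof.* Since $c$ is not the first member of $T_k$, $P_k$ remains Laurent after the flip. This gives (1).

On $U=1$ normalize $\kappa=1$. The triple $T_k$ is then $(i\tau^2,\tau,i\tau)$, with $V=-\tau^2$. By the recursion, $\lambda_{r_-}$ is an odd polynomial in $\tau$ of degree $p$ with unit leading coefficient, and $\lambda_{r_-}\equiv\pm\lambda_c \bmod\tau^3$. Modulo $1+i$, write $\tau=\theta+\theta^{-1}$; then $\lambda_{r_-}=\theta^p+\theta^{-p}$. So $\mathcal R$ has $d-1$ distinct roots modulo 2, which proves (2).

The two polynomials in (3) are $-\lambda_{r_-}^2$ and $-\lambda_{r_-}\lambda_{r_-}'$. If $\lambda_{r_-}$ and $\lambda'_{r_-}$ both vanish, the whole triple $T_0$ vanishes. This happens exactly when $\tau=0$. $\square$

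### 2.4. Hyperbolic geometry

A root $\zeta$ of $\mathcal R$ gives numbers $\lambda_r$ with $\kappa=1$ and $\lambda_{r_\pm}=0$. Let $U_j\in\mathbb P^1$ be the coordinate $U$ of $T_{j-1}$, so $U_1=U_{k+1}=1$. With $D$ the Bloch–Wigner function, put
$$\operatorname{vol}(\zeta)=2\sum_{j=2}^kD(U_j),\qquad \operatorname{vol}(0)=0.$$
We use three known facts.

- The roots of $\mathcal R$ correspond to the irreducible characters $\rho_\zeta$ with meridian trace $-2$, and $\operatorname{tr}\rho_\zeta(\gamma_r)=2-\lambda_r^2$ [Ri, ASWY].
- The Sakuma–Weeks triangulation [SW] has two tetrahedra for each $2\le j\le k$. Under $\rho_\zeta$ both have shape $U_j$, for a suitable orientation. At the complete structure all the shapes lie in one open half-plane [GF, Appendix].
- The volume of a representation has absolute value at most $\operatorname{Vol}=\operatorname{Vol}(Y)$, with equality only if it is discrete and faithful [Fr].

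Hence there is one root $\zeta_+$ with all $\operatorname{Im}U_j>0$, and we take $\rho=\rho_{\zeta_+}$. With $\zeta_-=\overline{\zeta_+}$,
$$\operatorname{vol}(\zeta_\pm)=\pm\operatorname{Vol},\qquad|\operatorname{vol}(\zeta)|<\operatorname{Vol}\ \text{ for all other }\zeta.\tag{2.5}$$
By (2.3), the shapes satisfy the gluing equations
$$V_j^{\rm in}/V_j^{\rm out}=(1-U_j)^2,\qquad 2\le j\le k.\tag{2.6}$$
Here $V_j^{\rm in}$ is $U_{j-1}$ or $-U_j/U_{j-1}$ according as $\mathsf w_{j-1}=\mathsf L$ or $\mathsf R$. Likewise $V_j^{\rm out}$ is $1/U_{j+1}$ or $-U_{j+1}/U_j$ according as $\mathsf w_j=\mathsf L$ or $\mathsf R$.

## 3. Colored Jones polynomials

Fix $N$, and take $s_i=1$ and $\mu=q^{-N}$. Let the quantum torus act on rational functions of $U$ by
$$(Vg)(U)=(1-qU)g(qU).$$
By (2.1), the $\gamma_i$ preserve the space $\mathrm{Pol}$ of polynomials of degree less than $N$. Define
$$\Lambda_{\mathsf L}g=g(V)\cdot1,\qquad\Lambda_{\mathsf R}g=g(W)\cdot(qU;q)_{N-1}.$$
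Explicitly, $\Lambda_{\mathsf L}U^l=(qU;q)_l$, and $\Lambda_{\mathsf R}U^l$ is $U^l(qU;q)_{N-1-l}$ times a signed power of $q$.

These maps intertwine the moves. Indeed, the flip turns the relation $V-1+qU$ satisfied by $1$ into $(1-qU)V-1$. Then (2.3) turns this into the relation satisfied by $1$, respectively by $(qU;q)_{N-1}$. Put
$$\mathsf P_j=\Lambda_{\mathsf w_j}\cdots\Lambda_{\mathsf w_1}(qU;q)_{N-1},\qquad J_q(a)=(V^a\mathsf P_k)(1)=(q;q)_a\,\mathsf P_k(q^a).$$
Operators act on sequences indexed by $a\ge0$ by $U=q^a$, with $V$ the shift. Let $y$ be the curve $\gamma_2$ of $T_k$.

**Proposition 3.1.** *Let $q$ be a primitive $N$-th root of unity. There is a root of unity $\epsilon$ such that, for every polynomial $F$,*
$$\langle K\cup F(y)\rangle_N=\epsilon\,(F(\gamma_2)J_q)(0).$$
*Moreover $\mathsf P_0$ is killed by $g_1-1-q$ and by $g_2+g_3-4$.*

*Proof.* First let $A$ be generic. Let $H$ be the skein space of a ball with four $N$-colored boundary points, and let $e_i\in H$ be the trivial tangle in which $\gamma_i$ bounds a disc. The meridian acts by a scalar with $m^2=\mu+2+\mu^{-1}$. We have
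$$(\gamma_1+t+t^{-1})e_1=0,\qquad(t^{-1}\gamma_2+t\gamma_3+m^2)e_1=0,\tag{3.1}$$
and cyclically. For the second relation, resolve the crossing of a figure-eight curve around the two strands. This gives the relation up to exchanging $t$ and $t^{-1}$, and (2.2) applied to $\gamma_2\gamma_1e_1$ decides between the two.

By the fusion rules [Li], $\dim H=N$, the curve $\gamma_2$ has the eigenvalues $-t^{2l+1}-t^{-2l-1}$ for $0\le l<N$, and $e_3$ is cyclic for it. By (2.1), the same is true of $\gamma_2$ on $\mathrm{Pol}$ with cyclic vector $1$. The vector $1$ also satisfies the two relations of $e_3$. Those relations and (2.2) determine the action of $\gamma_1,\gamma_3$ on each $\gamma_2^le_3$. So there is a unique isomorphism of modules $\iota_T:H\to\mathrm{Pol}$ sending $e_3$ to $1$.

Write $\approx$ for equality up to a factor in $\pm A^{\mathbb Z}$. Any two triples are related by a diffeomorphism of the ball, which matches the $e_i$ up to framing. So the vectors $\iota_T(e_i)$ are independent of $T$ up to $\approx$.

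The move $\mathsf L$ fixes $r_3$, and $\Lambda_{\mathsf L}1=1$. The move $\mathsf R$ fixes $r_2$; the vector $\iota_T(e_2)$ is a multiple of the eigenvector $U^{N-1}$, and $\Lambda_{\mathsf R}U^{N-1}\approx U^{N-1}$. Hence $\iota_{\mathsf wT}\approx\Lambda_{\mathsf w}\iota_T$ for both moves. Since $\mathsf R$ makes $r_3$ the first member, $\iota_T(e_1)\approx\Lambda_{\mathsf R}1=\mathsf P_0$. With (3.1) this proves the last claim, and it shows that the lower tangle of $K$ is $\approx\mathsf P_k$ in $T_k$.

Let $\ell$ be the functional on $\mathrm{Pol}$ that closes up with the upper tangle, normalized by $\ell(1)=1$. Closing up $e_3$ gives an unknot. So $\ell$ computes normalized colored Jones polynomials up to framing, and each $\ell(\gamma_2^l\cdot1)$ is a Laurent polynomial in $A$.

On $U^l$, the operator $g_2$ has top term $-(\mu q^{l+1}-2+\mu^{-1}q^{-l-1})U^{l+1}$. This is nonzero at our root of unity when $l<N-1$, so $\ell$ specializes there. By (3.1) for the upper tangle, the specialization kills the image of $g_2+g_3-4$. By the same top terms, this property and $\ell(1)=1$ determine it. Evaluation at $U=1$ has both properties, so $\ell(g)=g(1)$. $\square$

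## 4. The perturbative functional

### 4.1. Two systems of difference equations

We need two choices of parameters, each with two operators written in $T_0$.

- **Kashaev parameters:** $\mu=1$ and all $s_i=1$. Put $\Gamma_1=g_1-1-q$ and $\Gamma_2=g_2+g_3-4$.
- **Dual parameters:** $\mu=q^{-1}$, with $s_i=q$ on the class of $r_+$ and $s_i=1$ otherwise. Put $\Gamma_1=g_1-2s_2$ and $\Gamma_2=qg_2+g_3-1-q-2s_2$.

Rewrite $\Gamma_1,\Gamma_2$ in $T_k$; their coefficients lie in $\mathbb Z[q^{\pm1}]$. Let them act on sequences $(z_a)_{a\ge0}$, with $U=q^a$ in the first case and $U=q^{a-1}$ in the second. This makes sense because the coefficients of $V^{-1}$ in (2.1) vanish at $a=0$.

We call $\Gamma_1z=\Gamma_2z=0$ the *Kashaev system* or the *dual system*. By Proposition 3.1, $J_q$ solves the Kashaev system. At $q=1$, Lemma 2.2 shows that both systems reduce to $V\mathcal R(V)z=0$.

Let $\zeta$ be a root of $V\mathcal R(V)$. A sequence of formal power series has *type $\zeta$* if each of its coefficients is $\zeta^a$ times a polynomial in $a$. For $\zeta=0$ this means that each coefficient is finitely supported.

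**Lemma 4.1.**
1. *On a fixed neighborhood of $q=1$, every $z_a$ is a linear combination of $z_0,\dots,z_{d-1}$ for all solutions $z$, with coefficients that are regular functions in $\mathbb Q(q)$.*
2. *With $q=e^h$, a formal solution of type $\zeta$ with $z_0=0$ vanishes.*

*Proof.* By Lemma 2.1, $\Gamma_1$ expresses every $z_a$ through $z_0,\dots,z_{p-1}$ over $\mathbb Z[q^{\pm1}]$. At $q=1$, finitely many equations from $\Gamma_2$ express $z_d,\dots,z_{p-1}$ through $z_0,\dots,z_{d-1}$. The relevant minor stays nonzero near $q=1$, which proves (1).

In (2), the lowest nonzero coefficient would solve $V\mathcal R(V)z=0$ and have type $\zeta$. It would be a multiple of $\zeta^a$, and so could not vanish at $a=0$. $\square$

### 4.2. The formal state integral

Let $q=e^\hbar$ and $U=e^z$, and let $V$ shift $z$ by $\hbar$. With $B_l$ the Bernoulli polynomials, the series
$$\varphi_\hbar(z)=\exp\sum_{l\ge0}\frac{B_l(1)}{l!}\hbar^{l-1}\operatorname{Li}_{2-l}(e^z)$$
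satisfies $V\varphi_\hbar=\varphi_\hbar/(1-qU)$. So multiplication by $\varphi_\hbar^2$ implements the flip for the Kashaev parameters. The substitutions (2.3) are implemented by the kernels
$$k_{\mathsf L}(z',z)=e^{zz'/\hbar+z},\qquad k_{\mathsf R}(z',z)=e^{(w^2/2+\pi iw)/\hbar-w/2},\quad w=z'-z.$$
The state integral of the Sakuma–Weeks triangulation is
$$I(a)=\int\prod_{j=1}^kk_{\mathsf w_j}(z_{j+1},z_j)\prod_{j=2}^k\varphi_\hbar(z_j)^2\,dz_j,\qquad z_1=0,\quad z_{k+1}=a\hbar.\tag{4.1}$$
We read it as a formal Gaussian integral at $z_j=\log U_j(\zeta_+)$. By (2.6), the gradient of the $\hbar^{-1}$-term of the exponent lies in $2\pi i\mathbb Z^{k-1}$ there. We remove it by a factor $\exp(2\pi i\sum n_jz_j/\hbar)$, which commutes with the shifts. The Hessian is nondegenerate, because its imaginary part is $\operatorname{diag}(2\operatorname{Im}U_j/|1-U_j|^2)$.

**Lemma 4.2.** *The sequence $I(a)/I(0)$ has type $\zeta_+$ and solves the Kashaev system.*

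*Proof.* The dependence on $a$ is an insertion of $e^{az_k}$ or of $(-1)^aq^{a(a-1)/2}e^{-az_k}$. By Wick's theorem this gives the type.

Formal Gaussian integration is invariant under $z_j\mapsto z_j+\hbar$. We may therefore move $\Gamma_i$ down the chain until $\mathrm{Fl}(\Gamma_i)$, written in $T_0$, acts on $\delta(z_1)$. By (2.1) the result is zero. $\square$

The exterior of the upper tangle is a thickened disc with two holes, and $Y$ is obtained from it by attaching a 2-handle. So every link is a polynomial $[L]=F(A,m,y)$ in the skein module, with $F$ Laurent in $A$ [Le].

**Definition 4.3.** $\psi_K(L)=(F(A,2,\gamma_2)I)(0)/I(0)$, where $A=-e^{\hbar/4}$.

Theorem A will show that this does not depend on the choice of $F$. Its constant term is $F(-1,2,-2-\zeta_+)=L(\rho)$.

### 4.3. Proof of Theorem B

Let $K$ be any hyperbolic knot. As in [AGLR], we work with *even* links, meaning those that vanish in $H_1(Y;\mathbb Z/2)$. An odd link becomes even after adding $m$.

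At $A=-1$ the even skein module is the even part $\mathcal O$ of the character ring [PS]. Fix disjoint even links $y_1,\dots,y_r$ that generate $\mathcal O$ together with $m^2$. For two-bridge knots take $y$ alone.

**Definition 4.4.** A *perturbative functional* is a map $\psi$ from the even skein module to $\mathbb C[[\hbar]]$, linear over $A=-e^{\hbar/4}$, such that:
- $\psi(\emptyset)=1$ and $\psi(L\sqcup m^2)=4\psi(L)$;
- $\psi\big(\prod_i(y_i-y_i(\rho))^{n_i}\big)\to0$ in the $\hbar$-adic topology as $\sum n_i\to\infty$, where powers mean parallel copies.

*Uniqueness.* The lowest nonzero coefficient of the difference of two such functionals is a linear form on $\mathcal O$. It kills $1$, the ideal $(m^2-4)$, and a power of the maximal ideal of $\rho$. The character scheme is smooth at $\rho$, with the trace of $m$ as a local coordinate [Po]. So this form is zero.

*The functional $\psi_K$.* On sequences of type $\zeta_+$, the operator $\gamma_2-y(\rho)$ is $-(V-\zeta_+)$ plus terms $\hbar^lO_l$, $l\geq1$. The first term lowers the polynomial degree, and $O_l$ raises it by at most $l$. So the second condition holds. The first holds by Theorem A.

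*The series of [AGLR].* This is $\mathcal Z(\operatorname{Tr}L)$, where $\mathcal Z$ is normalized formal Gaussian integration on the quantum gluing module [AGLR, §3]. On Weyl symbols, $\mathcal Z=\sum_l\hbar^lD_l$, where $D_l$ is a differential operator of order at most $2l$ evaluated at the geometric shapes. The meridian formula says that adding $m^2$ multiplies the quantum trace by $2+M+M^{-1}$, where $M$ is the meridian monomial. Since $\mathcal Z$ sets $M=1$, the first condition holds.

For the second condition, work near $A=1$. This changes each link by a sign that is multiplicative under disjoint union [Ba]. Let $L_1,\dots,L_n$ be disjoint even links.

In each face suspension, a tangle is reduced to products of elementary arcs by moves that do not depend on its states [PP, §4]. Cups, caps and half twists involve one strand. Height exchanges and Weyl reorderings involve two, and their matrices are the identity at $A=1$. Give each $L_i$ an extra state, "absent", of weight $-L_i(\rho)$. The symbol of $\operatorname{Tr}\prod(L_i-L_i(\rho))$ is then a state sum whose weights are products of one-component factors and of two-strand factors $1+O(\hbar)$.

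In a term of order $\hbar^l$, at least $n-2l$ of the $L_i$ enter only through their classical weights. Each of these contributes its classical trace minus $L_i(\rho)$, which vanishes at the geometric shapes. Hence $\mathcal Z$ takes the symbol to $O(\hbar^{n/2})$. This works for every choice of the $y_i$, and completes the proof. $\square$

## 5. The integrals $Z(b)$

### 5.1. Two commuting quantum tori

Let $b$ lie in a small complex neighborhood of a positive number. All estimates in this section are locally uniform in $b$. Put
$$q=e^{2\pi ib^2},\qquad U=e^{2\pi bx},\qquad Vf(x)=f(x+ib).$$
Define $\tilde q,\tilde U,\tilde V$ by replacing $b$ with $1/b$. The two quantum tori commute. **The first carries the dual parameters and the second carries the Kashaev parameters.**

Let $\varphi(x)=\Phi_b(x+i(b+b^{-1})/2)$, where $\Phi_b$ is Faddeev's quantum dilogarithm. We use the following standard properties [AK, Appendix].

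- $V\varphi=\varphi/(1-qU)$ and $\tilde V\varphi=\varphi/(1-\tilde q\tilde U)$.
- Counted with multiplicity, the poles of $\varphi$ are $\Pi_+=\{iab+in/b:a,n\ge0\}$ and its zeros are $\Pi_-=\{iab+in/b:a,n\le-1\}$.
- In sectors around the real axis, $\varphi\to1$ on the left and $\varphi\sim e^{\pi ix^2+O(x)}$ on the right.
- For real $b$ and $x$, $|\varphi(-ib)|=b$ and $|\varphi(x-ib/2)|^2=(1+e^{2\pi x/b})^{-1}$.

The flip of both tori is implemented by
$$(\mathrm{Fl}f)(x)=\varphi(x)\varphi(x-\sigma)f(x-\sigma),$$
where $\sigma=0$ if $s_1=1$ and $\sigma=ib$ if $s_1=q$. The substitutions (2.3) are implemented by
$$K_{\mathsf L}(\xi,x)=e^{-2\pi i\xi x+2\pi(b+1/b)x},\qquad K_{\mathsf R}(\xi,x)=e^{-\pi i(\xi-x)^2+\pi(b-1/b)(\xi-x)}.$$

Call $h$ *admissible* if it is holomorphic on some region $\Omega=\{\operatorname{Im}x\le\varepsilon|\operatorname{Re}x|-C\}$ and satisfies the following bounds wherever $\operatorname{Im}x$ is bounded below in $\Omega$:
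$$|h|\le e^{O(1+|x|)}\ \text{ for }\operatorname{Re}x\le0,\qquad|h|\le e^{O(1+|x|)}|e^{\pi ix^2}|\ \text{ for }\operatorname{Re}x\ge0.$$
Define $\mathcal K_{\mathsf L}h(\xi)=\int K_{\mathsf L}(\xi,x)h(x)\,dx$. The contour lies in $\Omega$, comes in horizontally from $-\infty$ to a point $x_0\in i\mathbb R$, and leaves along a ray of slope $\varepsilon$. Define $\mathcal K_{\mathsf R}$ using the mirror image contour.

**Lemma 5.1.** *The function $f=\mathcal K_{\mathsf w}h$ is holomorphic on a half-plane $\operatorname{Im}\xi\ge C_1$, and $\mathcal K_{\mathsf w}$ implements (2.3) for both tori. For some $\varepsilon'>0$, on $C_1\le\operatorname{Im}\xi\le\varepsilon'|\operatorname{Re}\xi|$,*
$$|f|\le e^{O(|\xi|)}\ \text{ on the left},\qquad|f|\le e^{O(|\xi|)}|e^{-\pi i\xi^2}|\ \text{ on the right}.$$

*Proof.* Take $\mathsf w=\mathsf L$. The horizontal half converges for large $\operatorname{Im}\xi$ and contributes $e^{O(|\xi|)}$. The ray converges for all $\xi$, by Gaussian decay. Contours can be shifted downward in $\Omega$, which gives (2.3).

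For $\xi$ in the left region, $|e^{-2\pi i\xi x}|$ is non-increasing along the ray. This gives the left bound.

For $\xi$ in the right region, replace the ray by the segment from $x_0$ to $\xi$ followed by a ray of slope $\varepsilon$. On this path $\operatorname{Im}(x-\xi)^2\ge0$, and the integrand is at most $e^{O(1+|x|)}|e^{\pi i(x-\xi)^2}e^{-\pi i\xi^2}|$. This gives the right bound.

For $\mathsf w=\mathsf R$, apply the same argument to $e^{-\pi ix^2}h$ after the reflection $x\mapsto-\bar x$. $\square$

Write $\doteq$ for equality up to a constant factor, of modulus one when $b$ is real. Put
$$\Psi=\frac1{\varphi},\qquad f_0=\frac{\Psi}{1-\tilde U}=\frac1{\varphi(x-i/b)}.$$
The Fourier transform formulas for $\Phi_b^{\pm1}$ and the inversion relation [AK, Appendix] give
$$\mathcal K_{\mathsf L}\varphi\doteq\Psi,\qquad\mathcal K_{\mathsf R}\varphi\doteq f_0.\tag{5.1}$$

### 5.2. The wave functions

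We have $Vf_0=(1-qU)f_0$ and $\tilde Vf_0=(1-\tilde U)f_0$. By (2.1), $f_0$ is therefore killed by $\Gamma_1$, $\Gamma_2$ and $\tilde\Gamma_1$. Define
$$h_j=\mathrm{Fl}f_{j-1},\qquad f_j=\mathcal K_{\mathsf w_j}h_j.$$
The first step is special, since $h_1=\varphi/(1-\tilde U)$ has poles on both sides. For it we use a contour $\mathcal C$ with the usual ends that passes between $-ib$ and $0$. The estimates of Lemma 5.1 are unaffected.

**Proposition 5.2.** *For $1\le j\le k$, the function $f_j$ is meromorphic in $(x,b)$, with poles in $\Pi_-$. It is killed by $\Gamma_1,\Gamma_2,\tilde\Gamma_1$ written in $T_j$. The function $h_{j+1}=\mathrm{Fl}f_j$ is admissible, with poles in $\Pi_+$.*

*Proof.* We first check the equations for $j=1$. If $\Gamma=\sum_la_l(U)V^l$ in $T_0$, then applying the rewritten operator to $f_1$ gives
$$\sum_l\int_{\mathcal C-ilb}K_{\mathsf w_1}(\xi,x)\,a_l(U)\varphi(x)^2f_0(x+ilb)\,dx.$$
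This vanishes provided each contour can be moved to $\mathcal C$. For $l\ge0$ it can, since the poles of $\varphi$ lie above $\mathcal C$ and those of $f_0$ lie below. The same applies to $\tilde\Gamma_1$.

The only term with $l<0$ occurs in $\Gamma_2$, where $a_{-1}=-s_2U^{-1}(1-U)^3$. Then
$$a_{-1}\varphi(x)^2f_0(x-ib)=-s_2U^{-1}\frac{1-U}{1-\tilde U}\,\varphi(x-ib),$$
which has no pole between $\mathcal C$ and $\mathcal C+ib$.

Now suppose $f_j$ satisfies the equations and the conclusions of Lemma 5.1. In an upper half-plane, $h=h_{j+1}$ is meromorphic with poles in $\Pi_+$, and it is killed by the flipped operators. By Lemma 2.1, $\mathrm{Fl}(\Gamma_1)h=0$ expresses $h(x)$ through the values $h(x+ilb)$, $l\ge1$, with entire coefficients. This continues $h$ meromorphically to the plane. It also extends the bounds downward to any horizontal strip, for large $|\operatorname{Re}x|$.

Let $b^2\notin\mathbb Q$, and let $x$ be a pole of $h$. By the recurrence, $x+ilb$ is a pole for arbitrarily large $l$, and so lies in $\Pi_+$ for some $l$. Using $\tilde\Gamma_1$ instead, $x+il'/b\in\Pi_+$ for some $l'$. Since $b$ and $1/b$ are independent over $\mathbb Z$, we get $x\in\Pi_+$.

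The poles of $f_j$ now lie in $\Pi_-\cup(\Pi_+-\sigma)$. The same argument run downward, using the highest coefficients in Lemma 2.1, shows that they lie in $\Pi_-$.

The polar sets in $(x,b)$ are unions of curves $x=iab+in/b$, so both conclusions extend to all $b$. Thus $h_{j+1}$ is admissible, and Lemma 5.1 continues the induction. $\square$

**Definition 5.3.** For $a,n\ge0$, put $Z(a,n;b)=f_k\big(i(a-1)b+in/b\big)$.

This is holomorphic in $b$. For $b^2\notin\mathbb Q$, $f_k$ is regular at $iab+in/b$ for all $a\in\mathbb Z$ and $n\geq0$. So $Z(\cdot,n;b)$ solves the dual system, and by continuity it does so for all $b$.

## 6. Three properties of $Z(b)$

### 6.1. Rational $b^2$

**Proposition 6.1.** *Let $b^2=N'/N$ in lowest terms, so that $q$ has order $N$ and $\tilde q$ has order $N'$. Then*
$$\sum_l\mathcal R_l\,Z(lN,n;b)\doteq b^{-1}J_{\tilde q}(n),$$
*with a phase that is independent of $n$.*

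*Proof.* The operators $u=U^N=\tilde U^{N'}$ and $v=V^N=\tilde V^{N'}$ are central. Under the moves they transform like the classical $U,V$. We claim that
$$P_j(u,v)f_j\doteq\vartheta_j(u)\,\mathsf P_j(\tilde U)\,\Psi,\tag{6.1}$$
where $\mathsf P_j$ is formed with $\tilde q$ and $N'$. Here $\vartheta_j$ is $1/(1-u)$, $1/u$ or $1$, according as the class of $r_-$ occupies the first, second or third place in $T_j$.

For $j=0$ this is the definition of $f_0$. Suppose it holds for $j$, with right side $g(\tilde U)\Psi$. The flip turns the right side into $g\varphi$.

If the class of $r_-$ is not flipped, $P_j$ becomes $P_{j+1}$. If it is, then $P_{j+1}$ has the extra factor $\lambda_1/\lambda_1'=-(1-u)v$, which acts on $g\varphi$ by $-1$. In either case $P_{j+1}h_{j+1}\doteq g\varphi$, with $P_{j+1}$ a Laurent polynomial in the flipped coordinates.

We may now apply $\mathcal K_{\mathsf w}$. When $j=0$, multiply by $1-u$ first; this removes the poles below $\mathcal C$, so the contour becomes free. Since $(1-u)^{-1}\varphi=v\varphi$, (5.1) gives
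$$\mathcal K_{\mathsf L}(g\varphi)\doteq(g(\tilde V)\cdot1)\,\Psi,\qquad\mathcal K_{\mathsf R}(g\varphi)\doteq\big(g(\tilde W)\cdot(1-\tilde U)^{-1}\big)\Psi,$$
with the action of Section 3. In that action $v=1-u$ and $\tilde W^{N'}=u/(u-1)$. So $\mathsf P_j$ is replaced by $\Lambda_{\mathsf w}\mathsf P_j$, and $\vartheta_j(u)$ is replaced by $\vartheta_j(1-u)$ or by $\vartheta_j(u/(u-1))/(1-u)$. This proves (6.1).

Take $j=k$ and let $x\to x_0=-ib+in/b$, where $u=1$. Since $K$ is a knot, $\vartheta_k(1)=1$. So the right side tends to $(\tilde q;\tilde q)_n\mathsf P_k(\tilde q^n)/\varphi(-ib)\doteq b^{-1}J_{\tilde q}(n)$.

On the left, the terms with $v^l$, $l\geq0$, give the stated sum. It remains to see that the terms with $v^{-l}$, $l>0$, tend to zero. By Proposition 5.2, $\varphi(x)\varphi(x+ib)f_k(x)$ is regular at $x_0-ilNb$, or else $f_k$ itself is. Counting points of $\Pi_-$ shows that the first two factors vanish there to orders at most $l$ and $l-1$. So $f_k$ has a pole of order at most $2l-1$, while its coefficient has a zero of order at least $2l$ by Lemma 2.2. $\square$

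### 6.2. The value at $b=1$

**Proposition 6.2.** *We have $Z(a,n;1)=\sum_\zeta c_\zeta\zeta^{a+n}$, summed over the roots of $V\mathcal R(V)$, with $0^0=1$. All $c_\zeta$ are nonzero, and*
$$|c_\zeta/c_{\bar\zeta}|=e^{-\operatorname{vol}(\zeta)/\pi}.$$

*Proof.* At $b=1$, $Z$ depends only on $a+n$, and $J_1(n)=\delta_{n,0}$. So Proposition 6.1 gives the expansion, with $c_0\ne0$.

The only pole of $h_1$ below $\mathcal C$ is a simple one at $-i$. Hence $f_1$ is a multiple of $\vartheta_1\Psi$ plus a nonzero multiple $f_1^\flat$ of $K_{\mathsf w_1}(x,-i)$. The first summand propagates to a multiple of $\vartheta_k\Psi$, which vanishes at $il$ for $l\ge0$. The second propagates to functions $f_j^\flat$ with $P_j(U,V)f_j^\flat=0$.

Parametrize the line $\lambda_{r_-}=0$ by the triple $(0,\tau,i\tau)$ on $T_0$. The polynomial $P_j$ vanishes simply along it. For generic $\tau$, let $(U_0,V_0)$ be its coordinates in $T_j$, and choose $\xi$ with $e^{2\pi\xi}=U_0$. The sequence $l\mapsto f_j^\flat(\xi+il)$ satisfies a recurrence with constant coefficients. Let $B$ be the coefficient of $V_0^l$ in it, and put
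$$\beta_j(\tau)=|B|\,|V_0|^{-\operatorname{Im}\xi}\,|d\xi/d\tau|.$$
This does not depend on the choice of $\xi$. We follow it through one move.

*The flip.* The closed formula for $\Phi_1$ [GK] gives
$$|\varphi(\xi)|=e^{-D(U_0)/2\pi}|1-U_0|^{-\operatorname{Im}\xi-1}.$$
The flip divides $V_0$ by $(1-U_0)^2$. So it multiplies $\beta$ by $e^{-D(U_0)/\pi}|1-U_0|^{-2}$. If $\sigma=i$, there is a further factor $|(1-U_0)/V_0|=|\lambda_1'/\lambda_1|$.

*The transform.* Let $Ph=0$, and now let $(U_0,V_0)$ and $B$ refer to $h$. We claim that the data $\hat B,\hat\xi$ of $\mathcal K_{\mathsf w}h$ satisfy
$$\hat B\,d\hat\xi=\pm iK_{\mathsf w}(\hat\xi,\xi)\,B\,d\xi.\tag{6.2}$$
Take $\mathsf w=\mathsf L$, so that $e^{2\pi\hat\xi}=1/V_0$. Write $P=(U-U_0)Q_1+(V-V_0)Q_2$. Then
$$B=(Q_2h)(\xi)/\partial_VP,\qquad\hat B=(\mathcal K_{\mathsf L}Q_1h)(\hat\xi)/\partial_UP.$$
Put $G(x)=K_{\mathsf L}(\hat\xi,x)(Q_2h)(x)/(U-U_0)$. The equation $Ph=0$ says that
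$$K_{\mathsf L}(\hat\xi,x)\,(Q_1h)(x)=V_0\big(G(x)-G(x+i)\big).$$
So the integral is a single residue, equal to $i(V_0/U_0)K_{\mathsf L}(\hat\xi,\xi)(Q_2h)(\xi)$. This gives (6.2). The case $\mathsf R$ differs only by multiplications by Gaussians. It follows that $\mathcal K_{\mathsf L}$ multiplies $\beta$ by $|U_0|^2$ and that $\mathcal K_{\mathsf R}$ preserves it.

Now $\beta_1$ is a constant times a power of $|\tau|$. By (2.4) and induction,
$$\beta_j=C|\tau|^e\,\Big|\frac{\lambda_+\lambda_1^2}{\lambda_2^2\lambda_3^2}\Big|\,\exp\Big(-\frac1\pi\sum_{l=2}^jD(U_l)\Big).$$
Here $C>0$ and $e$ are independent of $j$, the $\lambda_i$ belong to $T_j$, and $\lambda_+$ is the one in the class of $r_+$.

Let $j=k$, and let $\tau$ tend to the point given by a root $\zeta$ of $\mathcal R$. There $\tau$ and the three $\lambda_i$ are nonzero. Since $\zeta$ is a simple root, $\xi$ is a local coordinate on the line. Taking $\xi\to il$ with $l$ large gives $B\to c_\zeta\zeta^{l+1}$. As $D$ is continuous on $\mathbb P^1$, we find that $|c_\zeta|$ is $e^{-\operatorname{vol}(\zeta)/2\pi}$ times a positive factor. That factor is unchanged by complex conjugation, while $\operatorname{vol}(\bar\zeta)=-\operatorname{vol}(\zeta)$. $\square$

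### 6.3. Small $b$

**Proposition 6.3.** *For fixed $a$, $|Z(a,0;N^{-1/2})|\le N^Ce^{-N\operatorname{Vol}/2\pi}$ for large $N$.*

*Proof.* At $\zeta_-$ write $\arg U_j=-\alpha_j$, with $0<\alpha_j<\pi$ for $2\le j\le k$ and $\alpha_1=\alpha_{k+1}=0$. Put $\theta_j=\arg(1-U_j)\in(0,\pi-\alpha_j)$. Define
$$\alpha_j^{\rm in}=\begin{cases}-\alpha_{j-1}&\mathsf w_{j-1}=\mathsf L,\\\alpha_{j-1}-\alpha_j-\pi&\mathsf w_{j-1}=\mathsf R,\end{cases}\qquad\alpha_j^{\rm out}=\begin{cases}2\pi-\alpha_{j+1}&\mathsf w_j=\mathsf L,\\\pi-\alpha_j+\alpha_{j+1}&\mathsf w_j=\mathsf R.\end{cases}$$
By (2.6), $\alpha_j^{\rm in}+\alpha_j^{\rm out}\equiv2\theta_j \pmod{2\pi}$. In each of the four cases, the stated ranges force the two sides to differ by less than $2\pi$. So they are equal. Also $\pi<\alpha_1^{\rm out}<2\pi$.

Write $Z(a,0;b)$ as the iterated integral of the kernels and flip factors over the lines
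$$x_1=\frac{\ell_1}{2\pi b}-\frac{ib}2,\qquad x_j=\frac{\ell_j-i\alpha_j}{2\pi b}\quad(2\le j\le k),\qquad\ell_j\in\mathbb R.$$
On the first line, $|h_1|=(1+e^{N\ell_1})^{-3/2}$. On the others, the standard semiclassical estimate [AK, BGP] gives
$$\log|\varphi(x_j)|=\frac N{2\pi}F_j(\ell_j)+O(1+|\ell_j|),\qquad F_j(\ell)=\operatorname{Im}\operatorname{Li}_2(e^{\ell-i\alpha_j}),$$
and likewise at $x_j-ib$. The logarithms of the moduli of the kernels are linear in the $\ell_j$. Collecting terms, the integrand is at most
$$\exp\Big(\frac N{2\pi}\Big[\alpha_1^{\rm out}\ell_1-3\pi\max(\ell_1,0)+2\sum_{j=2}^k\big(F_j(\ell_j)+\theta_j\ell_j\big)\Big]+O\big(1+\textstyle\sum|\ell_j|\big)\Big).$$
The derivative $F_j'=-\arg(1-e^{\ell-i\alpha_j})$ decreases from $0$ to $\alpha_j-\pi$. So $F_j+\theta_j\ell$ is concave, decreases linearly at both ends, and has maximum $D(U_j)$. The terms in $\ell_1$ also decrease linearly, with maximum $0$. Since $2\sum D(U_j)=-\operatorname{Vol}$, the integral obeys the stated bound.

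It remains to see that these horizontal integrals compute the $f_j$. The half of each line that is horizontal in Lemma 5.1 converges better as $\operatorname{Im}\xi$ increases, so it provides the analytic continuation. The other half may be rotated onto a ray of positive slope by the Phragmén–Lindelöf principle. Indeed, the integrand has exponential type in the sector between them and decays exponentially on both sides. $\square$

## 7. Proof of Theorem A

### 7.1. The Taylor series at $b=1$

**Lemma 7.1.** *As power series in $h=2\pi i(b^2-1)$,*
$$Z(a,n;b)=\sum_\zeta e_\zeta(a;h)\,Z_\zeta(n;h).$$
*Here $e_\zeta$ is the solution of the dual system of type $\zeta$ with $e_\zeta(0)=1$. The sequence $Z_\zeta$ has type $\zeta$ and constant term $c_\zeta\zeta^n$. The coefficients of $e_{\bar\zeta}$ are the complex conjugates of those of $e_\zeta$.*

*Proof.* Each Taylor coefficient of $Z$ is a combination, with coefficients polynomial in $a$ and $n$, of the values at $l=a+n$ of the sequences
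$$F_{\alpha\beta}(l)=\partial_x^\alpha\partial_b^\beta f_k(i(l-1);1).$$
Differentiate $\Gamma_1f_k=0$. For large $l$, this expresses $V\mathcal R(V)^2F_{\alpha\beta}$ through sequences with lexicographically smaller $(\beta,\alpha)$, with coefficients polynomial in $l$. By induction, each $F_{\alpha\beta}$ is a sum of sequences of the types $\zeta$.

So $Z$ is a sum of parts whose coefficients are $\zeta^{a+n}$ times polynomials, together with a part whose coefficients are finitely supported. The types are linearly independent and are preserved by $\Gamma_1$ and $\Gamma_2$. Hence each part solves the dual system in $a$. Its value at $a=n=0$ has constant term $c_\zeta\ne0$.

Lemma 4.1(2) now gives the factorization. It also gives the last claim, since the system has real coefficients in $h$. $\square$

### 7.2. The recurrence in $N$

Let $q=e^{2\pi i/N}$, with $N$ large. By Lemma 4.1(1) there is a vector $\eta_N\in\mathbb C^d$ such that
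$$\sum_l\mathcal R_lz_{lN}=\sum_{a<d}\eta_N(a)z_a$$
for all solutions $z$ of the dual system. The conjugate vector $\bar\eta_N$ serves for $\bar q$.

Apply Proposition 6.1 with $b^2=1/N$ and $n=0$. It gives $|\sum_a\eta_N(a)Z(a,0;b)|=\sqrt N$. By Proposition 6.3,
$$\|\eta_N\|\ge N^{-C}e^{N\operatorname{Vol}/2\pi}.\tag{7.1}$$

Next apply it with $b_+^2=1+\frac1N$ and with $b_-^2=1-\frac1{N+2}$. The pairs $(q,\tilde q)$ are $(e^{2\pi i/N},e^{-2\pi i/(N+1)})$ and $(e^{-2\pi i/(N+2)},e^{2\pi i/(N+1)})$. Write $J_{N+1}$ for $J_{\tilde q}$ at $\tilde q=e^{2\pi i/(N+1)}$. Conjugating the first identity, we get
$$J_{N+1}(n)\doteq b_+\sum_{a<d}\bar\eta_N(a)\,\overline{Z(a,n;b_+)}\doteq b_-\sum_{a<d}\bar\eta_{N+2}(a)\,Z(a,n;b_-).\tag{7.2}$$

Fix an order $l\geq1$, and truncate the series of Lemma 7.1 modulo $h^l$. Put
$$\eta_{N,\zeta}=\sum_{a<d}\eta_N(a)\,e_\zeta(a;2\pi i/N).$$
The matrix $(e_\zeta(a))$ tends to an invertible Vandermonde matrix, so $\max_\zeta|\eta_{N,\zeta}|$ is comparable to $\|\eta_N\|$. With $h_\pm=2\pi i(b_\pm^2-1)$, (7.2) becomes
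$$J_{N+1}(n)\doteq b_+\sum_\zeta\overline{\eta_{N,\zeta}\,Z_\zeta(n;h_+)}+E\doteq b_-\sum_\zeta\overline{\eta_{N+2,\zeta}}\,Z_{\bar\zeta}(n;h_-)+E'.\tag{7.3}$$
For each fixed $n$, the errors are $O\big(N^{-l}(\|\eta_N\|+\|\eta_{N+2}\|)\big)$.

Apply to (7.3) a high power of $\prod_{\zeta'\ne\bar\zeta}(V-\zeta')$, acting in $n$, and set $n=0$. This kills every truncated term except those indexed by $\zeta$. By Proposition 6.2,
$$|\eta_{N+2,\zeta}|=\big(e^{-\operatorname{vol}(\zeta)/\pi}+O(1/N)\big)|\eta_{N,\zeta}|+O(N^{-l}\|\eta_N\|).\tag{7.4}$$
Here we have absorbed $\|\eta_{N+2}\|$ into the error, since the same estimate shows that it is $O(\|\eta_N\|)$.

### 7.3. Conclusion

By (2.5), the multiplier in (7.4) is strictly largest at $\zeta_-$. Put
$$\varrho_N=\max_{\zeta\ne\zeta_-}|\eta_{N,\zeta}|\big/|\eta_{N,\zeta_-}|\in[0,\infty].$$
Suppose that $\varrho_N\ge1$ for all large $N$ of one parity. Then (7.4) bounds the growth of $\|\eta_N\|$ by the second largest multiplier, contradicting (7.1).

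So in each parity class $\varrho_N<1$ for some arbitrarily large $N$. From then on, (7.4) gives $\varrho_{N+2}\le\theta\varrho_N+O(N^{-l})$ with a fixed $\theta<1$. Hence $\varrho_N=O(N^{-l})$.

Substituting in (7.3), we find that $J_{N+1}(0)\ne0$ for large $N$, and that
$$\frac{J_{N+1}(n)}{J_{N+1}(0)}=\frac{Z_{\zeta_+}(n;h_-)}{Z_{\zeta_+}(0;h_-)}+O(N^{-l}).$$
The order $l$ was arbitrary, and $h_-$ is an analytic function of $1/(N+1)$. Thus $J_N(n)/J_N(0)$ has an asymptotic expansion in $\hbar=2\pi i/N$, and this expansion has type $\zeta_+$.

It solves the Kashaev system, because $J_N$ does. By Lemmas 4.1(2) and 4.2, it equals $I(n)/I(0)$.

Finally, write $[L]=F(A,m,y)$. The meridian acts by $-A^{2N}-A^{-2N}=2$. By Proposition 3.1,
$$\frac{\langle K\cup L\rangle_N}{\langle K\rangle_N}=\frac{(F(A,2,\gamma_2)J_N)(0)}{J_N(0)}\sim\frac{(F(A,2,\gamma_2)I)(0)}{I(0)}=\psi_K(L).\qquad\square$$

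**Remark 7.2.** Equations (7.3) and (7.4) also give $|\langle K\rangle_N|=e^{N\operatorname{Vol}/2\pi+o(N)}$, as the volume conjecture predicts.

## 8. Example

The figure-eight knot has $\mathsf w_1=\mathsf L$ and $\mathsf w_2=\mathsf R$, with $U_2=e^{\pi i/3}$ and $\zeta_+=e^{2\pi i/3}$. The integral (4.1) is
$$I(a)=(-1)^aq^{a(a-1)/2}\int e^{(z^2/2-\pi iz)/\hbar+z/2-az}\,\varphi_\hbar(z)^2\,dz.$$
At $z=\pi i/3$, the second and third derivatives of the potential are $i\sqrt3$ and $-2$. Wick's theorem gives $I(1)/I(0)=e^{2\pi i/3}-\hbar/3+O(\hbar^2)$. Therefore
$$\psi_K(y)=-e^{\hbar/2}\Big(2+\frac{I(1)}{I(0)}\Big)=-\frac{3+i\sqrt3}2-\frac{5+3i\sqrt3}{12}\,\hbar+O(\hbar^2).$$

For comparison, Section 3 with $N=3$ gives $J_3(0)=13$, the Kashaev invariant, and $J_3(1)=-6+i\sqrt3$. Their ratio is about $-0.46+0.13i$. The first two terms of $I(1)/I(0)$ at $\hbar=2\pi i/3$ give about $-0.50+0.17i$.
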